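\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,mathtools,geometry,hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\Hf}{{\mathbb H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\D}{\nabla}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ip}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Partial regularity and two-phase points]{Partial regularity and two-phase points for a superlinear free boundary problem}
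\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary of $\R^m$-valued minimizers of
$$
\int_\Omega\Big(|\D\uu|^2+\frac2p|\uu|^p\Big),\qquad \Omega\subset\R^n,\quad 0<p<1.
$$
De Silva, Jeon and Shahgholian showed that it is analytic wherever $\uu$ is close to a half-space solution.

First, we show that it is enough for $\uu$ to vanish on most of a half-ball. Then we prove partial regularity theorems that need no flatness assumption, with an optimal bound on the singular set when $\uu$ takes values in a convex cone of subcritical aperture. Finally, for $m=1$, we prove that flat two-phase free boundaries are $C^1$ in every dimension. As a result, both free boundaries of any scalar minimizer are $C^1$ outside a closed set of dimension at most $n-3$. This extends the planar theorem of Lindgren and Petrosyan.
\end{abstract}

\maketitle

\tableofcontents

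\section{Introduction and Background}

\subsection{Energy minimizers}

Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $m\ge1$. The Alt--Phillips energy of a map $\uu:\Omega\to\R^m$ is
$$
E(\uu,\Omega):=\int_\Omega\Big(|\D\uu|^2+\frac2p|\uu|^p\Big),\qquad 0<p<2.
$$
We call $\uu\in W^{1,2}_{\rm loc}(\Omega;\R^m)$ a minimizer if no compactly supported perturbation lowers its energy. Such a map satisfies
\begin{equation}\label{eq:system}
\Delta\uu=|\uu|^{p-2}\uu\quad\text{in }\{|\uu|>0\},
\end{equation}
and its free boundary is $\Gamma(\uu):=\Omega\cap\partial\{|\uu|>0\}$.

Nonnegative scalar minimizers form the one-phase problem of \cite{AP}. Scalar minimizers with no sign condition form the two-phase problem, here with equal coefficients in the two phases. For systems with $1\le p<2$, the free boundary is $C^{1,\alpha}$ \cite{ASUW,FSW}, and in fact analytic \cite{FK}, near the points where a blow-up is a half-space solution. De Silva, Jeon and Shahgholian \cite{DJS} obtained the corresponding theorem in the nonconvex range $0<p<1$.

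Their theorem raises two questions. How much of the free boundary is regular? And what happens near the other one-dimensional minimizers, which are nonzero on both sides of a hyperplane? We address the first question for every $m$, and the second for $m=1$.

\subsection{Notation}

From now on $0<p<1$, and as in \cite{DJS},
$$
\ka:=\frac2{2-p}\in(1,2),\qquad c_p:=[\ka(\ka-1)]^{\frac1{p-2}},\qquad u_0(t):=c_p(t^+)^\ka .
$$
Thus $u_0''=u_0^{p-1}$ and $u_0'=\sqrt{2/p}\,u_0^{p/2}$ for $t>0$. The letters $e$ and $f$ stand for unit vectors of $\R^n$ and $\R^m$. The \emph{half-space solutions} are the maps $u_0(\ip{x,e})f$, and $\Hf$ is the set of all of them. A \emph{two-plane solution of angle $\theta\in[0,\pi]$} is a map
$$
u_0(\ip{x,e})f_++u_0(-\ip{x,e})f_-,\qquad \ip{f_+,f_-}=\cos\theta .
$$

We write $x=(x',x_n)$, $B_1^-=B_1\cap\{x_n<0\}$ and $\Sp=\partial B_1$, and $B_r'$ is a ball of $\R^{n-1}$. Both Lebesgue measure and surface measure on $\Sp$ are denoted by $|\cdot|$. Hausdorff dimension is denoted by $\dim$, and a negative upper bound on it means that the set is empty. A constant is universal if it is determined by $n$, $m$ and $p$. When $m=1$ we write $u$ for $\uu$.

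\subsection{Main results}

\begin{defn}
A point of $\Gamma(\uu)$ is \emph{regular} if, near it, $\Gamma(\uu)$ is an analytic hypersurface and $\uu$ vanishes identically on one side. We denote the set of regular points by $\Reg(\uu)$.
\end{defn}

In these terms, the main theorem of \cite{DJS} is the following.

\begin{thmA}[{\cite[Theorem 1.3]{DJS}}]
There is a universal $\bar\eps\in(0,1)$ with the following property. If $\uu$ is a minimizer in $B_1$ and, for some $e$ and $f$,
\begin{equation}\label{eq:flat}
|\uu-u_0(\ip{x,e})f|\le\bar\eps\ \text{ in }B_1,\qquad \uu\equiv0\ \text{ in }B_1\cap\{\ip{x,e}<-\bar\eps\},
\end{equation}
then $\Gamma(\uu)\cap B_{1/2}\subset\Reg(\uu)$.
\end{thmA}

Our first result prescribes neither the profile $u_0$ nor the direction $f$. It keeps only the condition on the zero set, and only in measure.

\begin{thm}\label{thm:onesided}
For every $M>0$ there is $\eps=\eps(n,m,p,M)>0$ such that, if $\uu$ is a minimizer in $B_1$ with $|\uu|\le M$ and
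$$
\big|\{|\uu|>0\}\cap B_1^-\big|\le\eps,
$$
then $\Gamma(\uu)\cap B_{1/2}\cap\{x_n<\eps\}\subset\Reg(\uu)$.
\end{thm}

This statement contains Theorem A, since \eqref{eq:flat} confines $\Gamma(\uu)$ to a thin slab. We deduce it from Theorem A and a Liouville theorem, Proposition~\ref{prop:half}. For minimizers, that proposition removes the energy hypothesis of \cite[Lemma 5.2]{DJS}.

The next theorem holds for all minimizers.

\begin{thm}\label{thm:partial}
Let $\uu$ be a minimizer in $\Omega$. With the exception of a set of dimension at most $n-3$, every point $x_0\in\Gamma(\uu)$ with
\begin{equation}\label{eq:density}
\liminf_{r\to0}\frac{|\{\uu=0\}\cap B_r(x_0)|}{|B_r|}>0
\end{equation}
is regular.
\end{thm}

Condition \eqref{eq:density} cannot be dropped in general, because some two-plane solutions are minimizers. It can be dropped when the range of $\uu$ excludes them. Let $\theta_p$ be the least angle of a minimizing two-plane solution with $m=2$; it does not depend on $n$. Let $n_p\le\infty$ be the least dimension in which there is a nonzero, nonnegative, $\ka$-homogeneous scalar minimizer outside $\Hf$. The \emph{aperture} of a closed cone $\cC\subset\R^m$ is the largest angle between two of its nonzero vectors.

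\begin{thm}\label{thm:cone}
We have $0<\theta_p\le\frac{2\pi}{2+p}$, and $\theta_p=\frac{2\pi}{2+p}$ if $p\le\frac23$. If a minimizer $\uu$ takes values in a closed convex cone $\cC$ of aperture less than $\theta_p$, then
$$
\dim\big(\Gamma(\uu)\setminus\Reg(\uu)\big)\le n-n_p .
$$
\end{thm}

The bounds on the aperture and on the dimension are both optimal, as the minimizers defining $\theta_p$ and $n_p$ show. In a Dirichlet problem it suffices that the boundary values lie in $\cC$, since projecting onto $\cC$ strictly lowers the energy of a map that leaves $\cC$.

It is known that $n_p\ge3$ \cite{AP}, that $n_p=3$ for $p$ close to $1$ \cite{SY}, and that $n_p\ge4$ for $p\le2/3$ \cite{FR}. By the last result, \emph{if $p\le2/3$ and $n\le3$, the whole free boundary of a minimizer with nonnegative components is analytic}. Theorems~\ref{thm:partial} and~\ref{thm:cone} are modeled on the theory of the vectorial Bernoulli problem \cite{CSY,MTV}, from which we borrow the idea of reducing blow-ups to scalar ones through an eigenvalue problem on the sphere. The threshold $2/3$ also appears in Ma's study \cite{Ma} of one-dimensional cones for ordered membranes.

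\subsection{Two-phase points}

Let $m=1$, and set $\Gamma^\pm(u):=\Omega\cap\partial\{\pm u>0\}$. The minimizing two-plane solutions are now the functions $U(\ip{x,e})$, where
$$
U(t):=u_0(t)-u_0(-t).
$$
Near this profile the two free boundaries may touch and separate. Our central result is a flatness theorem that covers such branch points.

\begin{thm}\label{thm:twophase}
Let $m=1$ and $Q:=B'_{1/2}\times(-\frac12,\frac12)$. There is a universal $\eps>0$ such that, if $u$ is a minimizer in $B_1$ with $|u-U(x_n)|\le\eps$, then
$$
Q\cap\{u>0\}=Q\cap\{x_n>h^+(x')\},\qquad Q\cap\{u<0\}=Q\cap\{x_n<h^-(x')\}
$$
for two functions $h^-\le h^+$ in $C^1(B'_{1/2})$, which are analytic in $\{h^-<h^+\}$. Moreover, $\D u/|\D u|$ is defined in $Q\cap\{u\ne0\}$ and extends continuously to $Q\cap\Gamma(u)$.
\end{thm}

\begin{thm}\label{thm:scalar}
Let $m=1$ and let $u$ be any minimizer in $\Omega$. There is a relatively closed set $\Sigma\subset\Gamma(u)$ with $\dim\Sigma\le n-3$ such that $\Gamma^+(u)\setminus\Sigma$ and $\Gamma^-(u)\setminus\Sigma$ are $C^1$ hypersurfaces.
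\end{thm}

The bound $n-3$ is attained for $p$ close to $1$, when the radial cone in $\R^3$ is a minimizer \cite{SY}.

Regularity at branch points is due to Shahgholian, Uraltseva and Weiss \cite{SUW} for $p=1$, to Fotouhi and Shahgholian \cite{FS} for flat solutions with $1<p<2$, and to De Philippis, Spolaor and Velichkov \cite{DSV} for the Bernoulli problem. For $0<p<1$, Lindgren and Petrosyan \cite{LP} proved $C^1$ regularity in the plane. To our knowledge the case $n\ge3$ was open; see \cite{AU} for a recent account and for measure estimates.

When $p\ge1$, one can show that flat solutions are monotone by applying the maximum principle to their derivatives. When $p<1$, the linearized operator $\Delta+(1-p)|u|^{p-2}$ has a singular potential of the wrong sign. We use stability instead, and run a De Giorgi iteration on the tilt $1-\partial_eu/|\D u|$. The idea of iterating on the tilt comes from Bellettini's work \cite{Bel} on stable minimal hypersurfaces, and our test function is a truncated variant of that of Sternberg and Zumbrun \cite{SZ}. The iteration needs a Sobolev inequality with the weight $|\D u|^2$, for which no lower bound is known in advance. We show that the equation itself supplies this inequality.

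The method is scalar, and we do not settle the regularity at two-phase points for $m\ge2$. Nor do we obtain a modulus of continuity for $\D h^\pm$. For $p=1$ these gradients need not be Dini continuous \cite{SUW}.

\subsection{Structure of the paper}

Section~\ref{sec:blowup} collects the tools for the blow-up analysis. Section~\ref{sec:cones} classifies several families of homogeneous minimizers, and Section~\ref{sec:partial} deduces Theorems~\ref{thm:onesided}--\ref{thm:cone}. Section~\ref{sec:tilt} contains the tilt estimate, from which we derive Theorems~\ref{thm:twophase} and~\ref{thm:scalar} in Section~\ref{sec:twophase}.

\section{Blow-ups of minimizers}\label{sec:blowup}

This section records standard facts in the form in which we use them. Besides Theorem A, we take two results from \cite{DJS}.

The first is \cite[Theorem 1.1]{DJS}: a minimizer in $B_1$ satisfies $\|\uu\|_{C^{1,\ka-1}(K)}\le C(K)(\|\uu\|_{W^{1,2}(B_1)}+1)$ for $K\Subset B_1$. The variation $(1+t\eta^2)\uu$ gives $\int|\D\uu|^2\eta^2\le4\int|\uu|^2|\D\eta|^2$ for any cutoff $\eta$. Hence
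\begin{equation}\label{eq:C1}
|\uu|\le M\text{ in }\Omega\quad\Longrightarrow\quad\|\uu\|_{C^{1,\ka-1}(K)}\le C(n,m,p,M,K,\Omega)\quad\text{for }K\Subset\Omega .
\end{equation}
By \eqref{eq:system}, $\uu$ is also real analytic in $\{|\uu|>0\}$, and $\Delta|\uu|\ge|\uu|^{p-1}$ there.

The second is \cite[Proposition 5.1]{DJS}: the Weiss energy
$$
W(\uu,x_0,r):=\frac1{r^{n+2\ka-2}}\Big[E(\uu,B_r(x_0))-\frac\ka r\int_{\partial B_r(x_0)}|\uu|^2\Big]
$$
is nondecreasing in $r$, and it is constant only if $\uu$ is $\ka$-homogeneous about $x_0$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item If $\uu$ is a minimizer in $\Omega$, $x_0\in\overline{\{|\uu|>0\}}$ and $B_r(x_0)\Subset\Omega$, then $\max_{\partial B_r(x_0)}|\uu|\ge c_0r^\ka$, with $c_0>0$ universal.
\item A locally uniformly bounded sequence of minimizers has a subsequence $\uu_j$ converging in $C^1_{\rm loc}(\Omega)$ to a minimizer $\uu$. If $\Gamma(\uu_j)\ni x_j\to x_0\in\Omega$, then $x_0\in\Gamma(\uu)$.
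\item A map depending on the first $d$ variables is a minimizer in $\R^n$ if and only if it is one in $\R^d$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By continuity we may assume $\uu(x_0)\ne0$. Since $2-p>1$, the function $|\uu|^{2-p}-\frac{2-p}{2n}|x-x_0|^2$ is subharmonic in $\{|\uu|>0\}$. It is positive at $x_0$ and nonpositive on $\Gamma(\uu)$, so it is positive somewhere on $\partial B_r(x_0)$.

(2) Use \eqref{eq:C1}, and pass to the limit in the comparison of $\uu_j$ with $\uu_j+\vp$. The last claim follows from (1).

(3) One implication follows by slicing. For the other, suppose that $\vp\in C_c^\infty(\R^d;\R^m)$ lowers the energy. Multiply it by a $1$-Lipschitz cutoff between the balls $B_R$ and $B_{R+1}$ of $\R^{n-d}$. The energy in $\R^n$ then changes by at most $-cR^{n-d}+CR^{n-d-1}$, which is negative for large $R$.
\end{proof}

A \emph{minimizing cone} is a nonzero $\ka$-homogeneous minimizer in the whole space. Set
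$$
\Gamma^0(\uu):=\Gamma(\uu)\cap\{\D\uu=0\},\qquad \uu_{x_0,r}(x):=r^{-\ka}\uu(x_0+rx).
$$
If $x_0\in\Gamma^0(\uu)$, the minimizers $\uu_{x_0,r}$ are locally uniformly bounded as $r\to0$, by \eqref{eq:C1}. Their subsequential limits are the \emph{blow-ups} of $\uu$ at $x_0$. They are minimizing cones, by Lemma~\ref{lem:basic} and the monotonicity of $W$.

\begin{lem}\label{lem:reg}
Let $\uu_j\to\uu$ be as in Lemma~\ref{lem:basic}(2), and suppose that $\uu$ has a blow-up in $\Hf$ at $x_0\in\Gamma^0(\uu)$. Then there is $r>0$ such that $\Gamma(\uu_j)\cap B_{r/2}(x_0)\subset\Reg(\uu_j)$ for large $j$. In particular, taking $\uu_j=\uu$, we have $x_0\in\Reg(\uu)$.
\end{lem}

\begin{proof}
Choose $r$ so that $|\uu_{x_0,r}-u_0(\ip{x,e})f|<\min\{\bar\eps,c_0\bar\eps^\ka\}$ in $\overline{B_2}$. The same holds for $(\uu_j)_{x_0,r}$ when $j$ is large. By Lemma~\ref{lem:basic}(1), this map vanishes in $B_1\cap\{\ip{x,e}<-\bar\eps\}$, so Theorem A applies to it.
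\end{proof}

\begin{lem}\label{lem:strata}
For $d\ge0$, let $\cS_d$ be the set of points of $\Gamma^0(\uu)$ at which no blow-up is invariant along a subspace of dimension $d+1$. For $d<0$, let $\cS_d=\emptyset$. Then $\dim\cS_d\le d$.
\end{lem}

\begin{proof}
This is Almgren's stratification argument. The density $\Theta_\uu(x):=W(\uu,x,0+)$ is finite on $\Gamma^0(\uu)$, and by monotonicity it is upper semicontinuous in the pair $(\uu,x)$. If $\vv$ is a minimizing cone and $y\in\Gamma^0(\vv)$, then $\Theta_\vv(y)\le W(\vv,y,\infty)=\Theta_\vv(0)$. In case of equality $\vv$ is homogeneous about $y$ as well, hence invariant along $\R y$.

By compactness, for $x_0\in\cS_d$ and $\de>0$ there is therefore $\eps>0$ such that, for every $r<\eps$, the set
$$
\{y\in\Gamma^0(\uu)\cap B_r(x_0):\Theta_\uu(y)\ge\Theta_\uu(x_0)-\eps\}
$$
lies within distance $\de r$ of a $d$-plane through $x_0$. This is the only property used in the covering argument of \cite[Section 3.4]{Sim}, which gives $\dim\cS_d\le d$.
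\end{proof}

\section{Classification of minimizing cones}\label{sec:cones}

The aim of this section is to identify the cones that arise in the proofs of the main theorems. With $\la:=\ka(\ka+n-2)$, a minimizing cone satisfies
\begin{equation}\label{eq:sphere}
-\Delta_\Sp\vv+|\vv|^{p-2}\vv=\la\vv\quad\text{in }\Sp\cap\{|\vv|>0\}.
\end{equation}
In integrals over $\Sp$, gradients are tangential.

\subsection{Cones with restricted range or support}

\begin{lem}\label{lem:component}
Let $\vv$ be a minimizing cone with $\ip{\vv,f}\ge c|\vv|$ for some $f$ and $c>0$, and let $D$ be a component of $\Sp\cap\{|\vv|>0\}$. Then $\vv/|\vv|$ is constant in $D$. If moreover $|D|\le|\Sp|/2$, then for some $e$ we have $D=\Sp\cap\{\ip{x,e}>0\}$ and $|\vv|=u_0(\ip{x,e})$ in $D$.
\end{lem}

\begin{proof}
There are three steps.

\medskip\noindent\emph{Step 1 (The direction).} Let $h=\ip{\vv,f}$. The ratio $\sigma=v^i/h$ is bounded in $D$, and $\operatorname{div}_\Sp(h^2\D\sigma)=0$ there by \eqref{eq:sphere}. Testing with $\sigma\zeta^2$, where $\zeta=\min\{1,(h-t)^+/t\}$, we get
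$$
\int_Dh^2\zeta^2|\D\sigma|^2\le4\int_D\sigma^2h^2|\D\zeta|^2\le C\int_{D\cap\{t<h<2t\}}|\D h|^2\to0\quad\text{as }t\to0 .
$$
Hence $\vv/h$ is constant in $D$.

\medskip\noindent\emph{Step 2 (A gradient bound).} Let $w=(|\vv|/c_p)^{1/\ka}$ in the cone over $D$, and $w=0$ elsewhere. By homogeneity, $\D h$ has a finite $C^{0,\ka-1}$ seminorm in $\R^n$, so $0\le h(x)-t|\D h(x)|+Ct^\ka$ for all $t>0$. Taking $t=h(x)^{1/\ka}$ gives $|\D h|\le Ch^{1-1/\ka}$. By Step 1, $w$ is therefore Lipschitz, with constant $L:=\sup_{\{w>0\}}|\D w|$, and
\begin{equation}\label{eq:w}
w\Delta w=(\ka-1)(1-|\D w|^2)\quad\text{in }\{w>0\}.
\end{equation}
We claim that $L\le1$. This is an estimate of Modica type, and we argue as in \cite[Section 4]{FR}. Pick $x_j$ with $|\D w(x_j)|\to L$. The functions $w(x_j+w(x_j)x)/w(x_j)$ solve \eqref{eq:w} and lie between $1/2$ and $3/2$ in $B_{1/(2L)}$. A subsequence converges smoothly near $0$ to a solution $\bar w$, and $P=|\D\bar w|^2$ attains its maximum $L^2$ at $0$. Since
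$$
\frac12\Delta P+(\ka-1)\frac{\ip{\D\bar w,\D P}}{\bar w}=|D^2\bar w|^2+(\ka-1)\frac{P(P-1)}{\bar w^2},
$$
we conclude that $L\le1$.

\medskip\noindent\emph{Step 3 (Symmetrization).} Assume $|D|\le|\Sp|/2$. We use the isoperimetric and P\'olya--Szeg\H o inequalities on the sphere; see \cite{Bae}. Let $0\le t\le\pi/2$. By Step 2, $w\le\sin t$ in the closed geodesic $t$-neighborhood of $\Sp\setminus D$. By the isoperimetric inequality, this neighborhood has measure at least $|\Sp\cap\{x_n\le\sin t\}|$. Thus
\begin{equation}\label{eq:distr}
|\Sp\cap\{w>s\}|\le|\Sp\cap\{x_n>s\}|\quad\text{for all }s\ge0 .
\end{equation}
On $\Sp$, let $v=u_0(w)$ and $\phi=u_0(x_n)$, and let $v^*$ be the symmetric decreasing rearrangement of $v$ about $e_n$. It is Lipschitz, and $v^*\le\phi$ by \eqref{eq:distr}.

Testing \eqref{eq:sphere} with $(v-t)^+$ and letting $t\to0$ gives $\int_\Sp(|\D v|^2+v^p)=\la\int_\Sp v^2$. Also, $\phi$ is a positive solution of \eqref{eq:sphere} in the open upper hemisphere $\Sp^+$. Hence, for Lipschitz $\xi$ with compact support in $\Sp^+$,
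$$
\int_{\Sp^+}\big(|\D\xi|^2+(\phi^{p-2}-\la)\xi^2\big)=\int_{\Sp^+}\phi^2|\D(\xi/\phi)|^2\ge0 .
$$
We take $\xi=(v^*-t)^+$ and let $t\to0$. Together with the P\'olya--Szeg\H o inequality, this yields
$$
\int_{\Sp^+}\big(|\D v^*|^2+(v^*)^p\big)\le\la\int_{\Sp^+}(v^*)^2\le\int_{\Sp^+}\big(|\D v^*|^2+\phi^{p-2}(v^*)^2\big).
$$
Since $v^*\le\phi$, we must have $v^*=\phi$ wherever $v^*>0$, and in particular at $e_n$. So $w(e)=1$ for some $e\in\Sp$. By Step 2 and homogeneity, $w(x)\ge t-|x-te|$ for all $t>0$. Letting $t\to\infty$ gives $w\ge\ip{x,e}^+$, and \eqref{eq:distr} forces equality.
\end{proof}

\begin{prop}\label{prop:half}
A minimizing cone that vanishes in a half-space belongs to $\Hf$.
\end{prop}

\begin{proof}
Let $\vv\equiv0$ in $\{x_n<0\}$, and let $h$ be any linear combination of its components. Then $h^\pm\in W^{1,2}_0(\Sp^+)$, and $\int_\Sp|\D h^\pm|^2\le\la\int_\Sp(h^\pm)^2$ by \eqref{eq:sphere}. The second Dirichlet eigenvalue of $\Sp^+$ is $2n$, and $\la<2n$ because $\ka<2$. By the min-max principle, one of $h^\pm$ vanishes identically.

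Consequently $h\mapsto\int_\Sp h$ is injective on the span of the components, so this span has dimension one. Thus $\vv=|\vv|f$ for some $f$, and Lemma~\ref{lem:component} applies.
\end{proof}

\subsection{Cones in one and two dimensions}

\begin{prop}\label{prop:angle}
The set of angles of minimizing two-plane solutions is the same for all $n\ge1$ and $m\ge2$. It is closed, contains $[\frac{2\pi}{2+p},\pi]$, and does not contain $0$. If $p\le2/3$, it equals $[\frac{2\pi}{2+p},\pi]$.
\end{prop}

\begin{proof}
Orthogonal projections in $\R^m$ do not increase the energy. By this and Lemma~\ref{lem:basic}(3), we may take $n=1$, $m=2$ and $\vv(t)=u_0(t)f_++u_0(-t)f_-$. The set is closed because the energy is continuous.

\medskip\noindent\emph{Step 1 (The angle $0$).} Let $v=c_p|t|^\ka$, so that $v''=v^{p-1}$ in the sense of distributions. Let $0\le\vp\in C_c^\infty(\R)$ equal $1$ near $0$. Replacing $v$ by $v+\de\vp$ changes the energy by
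$$
\de^2\int(\vp')^2+\frac2p\int\big[(v+\de\vp)^p-v^p-pv^{p-1}\de\vp\big].
$$
The bracket is nonpositive by concavity. For small $\de>0$ it is at most $-c\de^p$ in $\{v\le\de\}$, an interval of length comparable to $\de^{1-p/2}$. So the change is at most $C\de^2-c\de^{1+p/2}<0$.

\medskip\noindent\emph{Step 2 (Large angles).} The energy of a curve $\gamma$ equals $\ell(\gamma)+J(\gamma)$, where
$$
\ell(\gamma):=2\sqrt{2/p}\int|\gamma|^{p/2}|\gamma'|,\qquad J(\gamma):=\int\big(|\gamma'|-\sqrt{2/p}\,|\gamma|^{p/2}\big)^2 .
$$
Let $b=1+p/2$ and $R=\frac2b\sqrt{2/p}\,|\gamma|^b$. If $\gamma$ avoids the origin, define $\sigma$ by $\sigma'=b\,|(\gamma/|\gamma|)'|$. Then $\ell(\gamma)$ is the Euclidean length of the plane curve with polar coordinates $(R,\sigma)$.

On $[-T,T]$ we have $J(\vv)=0$ and $\ell(\vv)=2R_T$, where $R_T$ is the value of $R$ at the endpoints. Suppose that $b\theta\ge\pi$, and let $\gamma$ be a competitor. If $\gamma$ vanishes somewhere, then $\ell(\gamma)\ge\int|R'|\ge2R_T$. Otherwise $\sigma$ increases by at least $\pi$. Multiplying $\sigma$ by a suitable constant in $(0,1]$ does not increase the length, and produces a plane curve with antipodal endpoints. Again $\ell(\gamma)\ge2R_T$, so $\vv$ is a minimizer.

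\medskip\noindent\emph{Step 3 (Small angles).} Let $0<b\theta<\pi$ and $p\le2/3$. The segment between the points with polar coordinates $(R_1,0)$ and $(R_1,b\theta)$ has length $2R_1-\de$, with $\de>0$. It corresponds to a curve $\gamma$ from $\vv(-1)$ to $\vv(1)$ that avoids the origin. We parametrize $\gamma$ so that $J(\gamma)=0$, on an interval $[-1,1-\tau]$ with $\tau\in\R$. We extend it by $\vv$ for $t\le-1$, and by
$$
\gamma(t)=u_0\big(t+\tau\zeta(t)\big)f_+\quad\text{for }t\ge1-\tau .
$$
Here $\zeta=1$ for $t\le N$, $\zeta=2-\log t/\log N$ in $[N,N^2]$, and $\zeta=0$ for $t\ge N^2$. For large $N$ the function $t+\tau\zeta$ is increasing, so $\ell(\gamma)=\ell(\vv)-\de$ on $[-1,N^2]$. Since $2\ka-2\le1$,
$$
J(\gamma)=\tau^2\int_N^{N^2}u_0'(t+\tau\zeta)^2(\zeta')^2\le\frac C{\log^2N}\int_N^{N^2}\frac{dt}t=\frac C{\log N}.
$$
Hence $\gamma$ has less energy than $\vv$ when $N$ is large.
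\end{proof}

For $m=1$, the next statement goes back to \cite{AP,LP}.

\begin{prop}\label{prop:plane}
Let $\vv$ be a minimizing cone in $\R^2$. Then $\vv\in\Hf$, or $\vv$ is a two-plane solution of positive angle, or $m\ge2$ and $\vv$ vanishes only at the origin.
\end{prop}

\begin{proof}
Write $\vv=r^\ka\zz(\vartheta)$ in polar coordinates. Suppose first that $\zz$ has a zero, and let the arc $I$ be a component of $\{\zz\ne0\}$. In $I$ we have $\zz''+\ka^2\zz=|\zz|^{p-2}\zz$. The quantities $z^i(z^j)'-z^j(z^i)'$ are constant in $I$ and vanish at its endpoints. Hence $\zz=u_0(y)f_I$ in $I$, with $y>0$ and $f_I$ a constant unit vector. Equation \eqref{eq:w} for $w=ry$ shows that
$$
A:=y^{2\ka-2}\big((y')^2+y^2-1\big)\ \text{ is constant},\qquad y''+y=-(\ka-1)Ay^{1-2\ka}.
$$
At the endpoints of $I$ we have $|\zz'|^2=(c_p\ka)^2A$, so $A\ge0$.

Assume $A>0$. Then $y$ is strictly concave. If $Y$ is its maximum, then wherever $y<Y$,
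$$
(y')^2=Y^2-y^2+A\big(y^{2-2\ka}-Y^{2-2\ka}\big)>Y^2-y^2 .
$$
So $|I|<2\int_0^Y(Y^2-y^2)^{-1/2}dy=\pi$. On the other hand, $\int_I|\zz'|^2<\ka^2\int_I|\zz|^2$ gives $|I|>\pi/\ka>\pi/2$. Since $\zz$ is $C^1$ and $\zz'\ne0$ at the endpoints, the adjacent arcs have the same $A$ and the direction $-f_I$. The circle is then divided into an even number of arcs with lengths in $(\pi/2,\pi)$, which is impossible.

Thus $A=0$ and $y=\sin(\vartheta-\vartheta_I)$ on every arc. So $\vv$ is a half-space or a two-plane solution. The angle $0$ is excluded by Step 1 of the previous proof.

Finally, suppose that $m=1$ and $\zz$ has no zero. The second variation gives
$$
\int|\D\xi|^2\ge(1-p)\int|\vv|^{p-2}\xi^2\ge c\int\frac{\xi^2}{|x|^2}\quad\text{for all }\xi\in C_c^\infty(\R^2\setminus\{0\}).
$$
This fails for $\xi=\zeta(N^{-1}\log|x|)$, with $0\not\equiv\zeta\in C_c^\infty(\R)$ and $N$ large.
\end{proof}

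\section{Partial regularity for systems\\ (Proof of Theorems \ref{thm:onesided}, \ref{thm:partial} and \ref{thm:cone})}\label{sec:partial}

We now combine the results of the last two sections.

\begin{proof}[Proof of Theorem~\ref{thm:onesided}]
Suppose that the statement fails for minimizers $\uu_j$ with $\eps_j\to0$, at points $x_j\in\Gamma(\uu_j)\setminus\Reg(\uu_j)$. Along a subsequence, $\uu_j\to\uu$ and $x_j\to x_0\in\Gamma(\uu)\cap\overline{B_{1/2}}$, with $\ip{x_0,e_n}\le0$. The limit $\uu$ vanishes in $B_1^-$. Hence $\ip{x_0,e_n}=0$, $x_0\in\Gamma^0(\uu)$, and the blow-ups at $x_0$ vanish in $\{x_n<0\}$. They belong to $\Hf$ by Proposition~\ref{prop:half}. By Lemma~\ref{lem:reg}, $x_j$ is regular for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
Let $x_0\in\Gamma(\uu)\setminus\cS_{n-3}$ satisfy \eqref{eq:density}. Then $\D\uu(x_0)=0$, since otherwise $\{\uu=0\}$ would lie in a $C^1$ hypersurface near $x_0$. So some blow-up $\vv=\lim\uu_{x_0,r_j}$ depends on only two variables. By Fatou's lemma,
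$$
|\{\vv=0\}\cap B_1|\ge\limsup_{j\to\infty}|\{\uu_{x_0,r_j}=0\}\cap B_1|>0 .
$$
Lemma~\ref{lem:basic}(3) and Proposition~\ref{prop:plane} then give $\vv\in\Hf$, and $x_0$ is regular by Lemma~\ref{lem:reg}. We conclude by Lemma~\ref{lem:strata}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
The claims about $\theta_p$ are contained in Proposition~\ref{prop:angle}. The closed convex cone $\cC$ contains no line, so there are $f$ and $c>0$ with $\ip{z,f}\ge c|z|$ for all $z\in\cC$. The $C^1$ function $\ip{\uu,f}$ has a minimum at each $x_0\in\Gamma(\uu)$, whence $|\uu(x)|=o(|x-x_0|)$. Thus $\Gamma(\uu)=\Gamma^0(\uu)$.

Any blow-up $\vv$ takes values in $\cC$, so Lemma~\ref{lem:component} applies to it. Suppose that $\Sp\cap\{|\vv|>0\}$ is disconnected. One component has measure at most $|\Sp|/2$, and is therefore a hemisphere. Any other component is then a hemisphere too, necessarily the opposite one. So $\vv$ is a minimizing two-plane solution of angle less than $\theta_p$, which is impossible. Hence $\vv/|\vv|$ is constant, and $|\vv|$ is a nonnegative scalar minimizing cone.

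If $x_0\in\Gamma(\uu)\setminus\cS_{n-n_p}$, some blow-up at $x_0$ depends on fewer than $n_p$ variables. It lies in $\Hf$, by Lemma~\ref{lem:basic}(3) and the definition of $n_p$. Lemmas~\ref{lem:reg} and~\ref{lem:strata} finish the proof.
\end{proof}

\section{A tilt estimate}\label{sec:tilt}

In the rest of the paper $m=1$. The purpose of this section is to control the direction of $\D u$ uniformly up to the free boundary. No flatness is assumed.

\begin{thm}\label{thm:tilt}
Let $u$ be a minimizer in $B_2$ with $|u|\le M$. There is $C=C(n,p,M)$ such that, for every unit vector $e$,
$$
|\D u|-\partial_eu\le C\,\big\||\D u|-\partial_eu\big\|_{L^2(B_1)}\,|\D u|\quad\text{in }B_{1/2}.
$$
\end{thm}

In this section $u$ is as in the theorem, and constants depend on $n$, $p$ and $M$. We set
$$
a:=|\D u|,\qquad G:=B_1\cap\{u\ne0\}\cap\{a>0\}.
$$
Note that $a=0$ a.e.\ in $B_1\setminus G$. In the open set $G$ we have the smooth functions
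$$
\nu:=\frac{\D u}a,\qquad g:=1-\ip{\nu,e}=\frac12|\nu-e|^2,
$$
and they satisfy
\begin{equation}\label{eq:gradg}
|\D g|^2\le2g|\D\nu|^2 .
\end{equation}

The proof requires a Caccioppoli inequality and a Sobolev inequality for the measure $a^2dx$.

\begin{lem}\label{lem:cacc}
Let $\eta\in C_c^\infty(B_1)$. For $0\le k\le1/2$,
\begin{equation}\label{eq:cacc}
\int_Ga^2(g-k)^+|\D\nu|^2\eta^2\le2\int_Ga^2\big[(g-k)^+\big]^2|\D\eta|^2 .
\end{equation}
If $g\le1/2$ in $G$, then also
\begin{equation}\label{eq:cacc2}
\int_Ga^2|\D\nu|^2\eta^2\le-2\int_Ga^2\ip{\D g,\D(\eta^2)} .
\end{equation}
\end{lem}

\begin{proof}
The second variation of $E$ is singular on $\Gamma(u)$, so we first regularize the energy.

\medskip\noindent\emph{Step 1 (Approximation).} We claim that $u$ is the only minimizer of $E(\cdot,B_1)$ in $u+W_0^{1,2}(B_1)$. Let $\tilde u$ be another one, extended by $u$ outside $B_1$. It is a minimizer in $B_{3/2}$, hence continuous, and analytic where it is nonzero. Let $D$ be a component of $B_{3/2}\cap\{u\ne0\}$. Since $|u|$ is subharmonic in $D$, this set is not contained in $\overline{B_1}$. So $D$ meets the interior of $\{u=\tilde u\}$. By analyticity that interior is relatively closed in $D$, and $u=\tilde u$ in $D$. Exchanging the roles of $u$ and $\tilde u$ proves the claim.

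For $0<\de<1$ let $F_\de(t)=\frac2p(t^2+\de^2)^{p/2}$, and let $u_\de$ minimize $\int_{B_1}(|\D v|^2+F_\de(v))$ in $u+W_0^{1,2}(B_1)$. Then $u_\de$ is smooth in $B_1$, and $|u_\de|\le M$ by truncation. Since $0\le F_\de(t)-\frac2p|t|^p\le\frac2p\de^p$, we have $E(u_\de,B_1)\to E(u,B_1)$ as $\de\to0$. By the claim, $u_\de\to u$ weakly in $W^{1,2}(B_1)$. The convergence is strong because the energies converge.

If $h$ is the harmonic replacement of $u_\de$ in a ball of radius $r$, then $\int|\D(u_\de-h)|^2\le\int F_\de(h)\le Cr^n$. Morrey's argument, as in \cite[Section 2]{DJS}, gives local H\"older bounds for $u_\de$ that are independent of $\de$. So $u_\de\to u$ locally uniformly in $B_1$. By elliptic estimates, $u_\de\to u$ in $C^2_{\rm loc}(B_1\cap\{u\ne0\})$.

\medskip\noindent\emph{Step 2 (The smooth case).} In this step $a$, $\nu$ and $g$ refer to $u_\de$, and integrals involving $\nu$ or $g$ are taken over $\{a>0\}$. Let $V=\frac12F_\de''(u_\de)$. By minimality,
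\begin{equation}\label{eq:stab}
\int\big(|\D\xi|^2+V\xi^2\big)\ge0\quad\text{for all }\xi\in W_0^{1,2}(B_1).
\end{equation}
Each derivative of $u_\de$ lies in the kernel of $\Delta-V$. In $\{a>0\}$ we have $|D^2u_\de|^2=|\D a|^2+a^2|\D\nu|^2$, and therefore $\Delta a-Va=a|\D\nu|^2$. It follows that
\begin{equation}\label{eq:a}
\int\big(\ip{\D a,\D\psi}+Va\psi\big)=-\int a|\D\nu|^2\psi
\end{equation}
for every Lipschitz $\psi$ with compact support in $B_1$ and $|\psi|\le Ca$. Indeed, $\sgn(\psi)(|\psi|-t)^+$ has compact support in $\{a>0\}$, and we may let $t\to0$ because $a^2|\D\nu|^2\le|D^2u_\de|^2$.

Let $z:=(1-k)a-\partial_eu_\de=a(g-k)$. We take $\xi=z^+\eta$ in \eqref{eq:stab} and $\psi=z^+\eta^2$ in \eqref{eq:a}, and obtain
\begin{align*}
0&\le\int(z^+)^2|\D\eta|^2+\int\big(\ip{\D z,\D(z^+\eta^2)}+Vzz^+\eta^2\big)\\
&=\int(z^+)^2|\D\eta|^2-(1-k)\int a|\D\nu|^2z^+\eta^2 .
\end{align*}
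This gives \eqref{eq:cacc} for $u_\de$.

Next we take $\psi=\eta^2\partial_eu_\de$ in \eqref{eq:a}, and subtract the equation for $\partial_eu_\de$ tested with $\eta^2a$. Since $\partial_eu_\de=a(1-g)$, the result is
$$
\int a^2(1-g)|\D\nu|^2\eta^2=-\int a^2\ip{\D g,\D(\eta^2)} .
$$
We add \eqref{eq:cacc} with $k=1/2$ and use $(1-g)+(g-\frac12)^+\ge\frac12$, to get
\begin{equation}\label{eq:pre}
\frac12\int a^2|\D\nu|^2\eta^2\le-\int a^2\ip{\D g,\D(\eta^2)}+2\int a^2\big[(g-\tfrac12)^+\big]^2|\D\eta|^2 .
\end{equation}

\medskip\noindent\emph{Step 3 (The limit).} We restore the index $\de$. On the left-hand sides of \eqref{eq:cacc} and \eqref{eq:pre} we apply Fatou's lemma in $G$. The function $a_\de(g_\de-k)^+$ is a Lipschitz function of $\D u_\de$, so it converges in $L^2(B_1)$. This proves \eqref{eq:cacc}. It also shows that the last term in \eqref{eq:pre} tends to $0$ if $g\le1/2$ in $G$.

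By \eqref{eq:gradg} and \eqref{eq:cacc} for $u_\de$, with $k=0$, the fields $\eta a_\de\D g_\de$ are bounded in $L^2(B_1)$. They converge to $\eta a\D g$ pointwise in $G$, hence weakly in $L^2(G)$. Moreover $a_\de\to a$ in $L^2(B_1)$, and $a=0$ a.e.\ outside $G$. So the remaining term in \eqref{eq:pre} converges to $-\int_Ga^2\ip{\D g,\D(\eta^2)}$, and \eqref{eq:cacc2} follows.
\end{proof}

\begin{lem}\label{lem:sob}
Let $\chi:=1+\frac p{n(2+p)}$. Let $\phi=(g-k)^+\eta$, with $k\ge0$ and $0\le\eta\in C_c^\infty(B_1)$. Then
$$
\Big(\int_Ga^2\phi^{2\chi}\Big)^{1/\chi}\le C\cD,\qquad\text{where }\cD:=\int_Ga^2|\D\phi|^2 .
$$
\end{lem}

\begin{proof}
We extend $\phi$ by zero outside $G$. Both $\phi\D u$ and $a\phi$ are products of $\eta$ with a Lipschitz function of $\D u$. So they are locally Lipschitz in $\{u\ne0\}$, and their derivatives vanish a.e.\ in $\{u\ne0\}\setminus G$.

\medskip\noindent\emph{Step 1 (A Hardy inequality).} For $t>0$ let $\zeta=\sgn(u)(|u|^{1-p}-t)^+$. The field $\zeta\phi^2\D u$ is likewise Lipschitz, with compact support in $\{u\ne0\}$. We integrate its divergence and use \eqref{eq:system}:
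\begin{align*}
\int_{G\cap\{\zeta\ne0\}}\big[1-t|u|^{p-1}+(1-p)|u|^{-p}a^2\big]\phi^2&=-2\int_G\zeta\phi\ip{\D\phi,\D u}\\
&\le2M^{1-p}\|\phi\|_{L^2(G)}\cD^{1/2}.
\end{align*}
Let $t\to0$, by monotone convergence. Since $\phi$ is bounded, we first obtain $\|\phi\|_{L^2(G)}\le C\cD^{1/2}$, and then
\begin{equation}\label{eq:hardy}
\int_G\phi^2+\int_G|u|^{-p}a^2\phi^2\le C\cD .
\end{equation}

\medskip\noindent\emph{Step 2 (Higher integrability with a smaller weight).} By \eqref{eq:C1}, $a\le C$ in $B_{3/2}$. Let $x\in G$ and $r=c|u(x)|$, with $c$ small. Then $B_r(x)\subset B_{3/2}$ and $|u|\ge|u(x)|/2$ in $B_r(x)$. The interior gradient estimate for $\Delta\partial_iu=(p-1)|u|^{p-2}\partial_iu$ gives
$$
|D^2u(x)|\le C\big(r^{-1}+r|u(x)|^{p-2}\big)\le\frac C{|u(x)|}.
$$
Hence $\psi:=|u|a\phi$ satisfies $|\D\psi|\le C(\phi+a|\D\phi|)$ a.e.\ in $G$. The function $(\psi-t)^+$ is Lipschitz with compact support in $B_1$. We apply the usual Sobolev inequality to it, with exponent $q=\frac{2n}{n-1}$, and let $t\to0$. By \eqref{eq:hardy},
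\begin{equation}\label{eq:psi}
\int_G(|u|a\phi)^q\le C\cD^{q/2}.
\end{equation}

\medskip\noindent\emph{Step 3 (Interpolation).} The numbers
$$
t_1=\frac p{n(2+p)},\qquad t_2=\frac2{2+p},\qquad t_3=\frac{(n-1)p}{n(2+p)}
$$
add up to $1$. They satisfy $qt_3=pt_2$, $2t_2+qt_3=2$ and $t_1+t_2+\frac q2t_3=\chi$. Therefore
$$
a^2\phi^{2\chi}=(\phi^2)^{t_1}\big(|u|^{-p}a^2\phi^2\big)^{t_2}\big(|u|a\phi\big)^{qt_3}.
$$
H\"older's inequality, \eqref{eq:hardy} and \eqref{eq:psi} give $\int_Ga^2\phi^{2\chi}\le C\cD^\chi$.
\end{proof}

We can now carry out the iteration.

\begin{proof}[Proof of Theorem~\ref{thm:tilt}]
Let $\mu$ be the measure $a^2dx$ on $G$. Given $0<K\le1/2$, set
$$
k_j=K(1-2^{-j}),\qquad r_j=\frac12+2^{-j-1},\qquad I_j=\int_{B_{r_j}}\big[(g-k_j)^+\big]^2d\mu .
$$
Note that $I_0=\||\D u|-\partial_eu\|^2_{L^2(B_1)}$. We may assume $I_0>0$. Choose $0\le\eta_j\in C_c^\infty(B_{r_j})$ equal to $1$ in $B_{r_{j+1}}$, with $|\D\eta_j|\le C2^j$, and let $\phi_j=(g-k_{j+1})^+\eta_j$.

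In $\{g>k_{j+1}\}$ we have $g\le2^{j+1}(g-k_j)$, and so $|\D g|^2\le2^{j+2}(g-k_j)|\D\nu|^2$ by \eqref{eq:gradg}. Hence \eqref{eq:cacc} at the level $k_j$ gives
$$
\int|\D\phi_j|^2d\mu\le C8^jI_j .
$$
By Chebyshev's inequality, $\mu(\{\phi_j>0\})\le4^{j+1}K^{-2}I_j$. With $\beta=1-1/\chi$, H\"older's inequality and Lemma~\ref{lem:sob} yield
$$
I_{j+1}\le\Big(\int\phi_j^{2\chi}d\mu\Big)^{1/\chi}\mu(\{\phi_j>0\})^\beta\le C\,32^jK^{-2\beta}I_j^{1+\beta}.
$$
Thus $Y_j=I_j/K^2$ satisfies $Y_{j+1}\le C\,32^jY_j^{1+\beta}$. Consequently there is $C_*=C_*(n,p,M)$ such that $I_j\to0$ whenever $K\ge C_*I_0^{1/2}$. In that case $g\le K$ in $G\cap B_{1/2}$.

If $C_*I_0^{1/2}\le1/2$, we take $K=C_*I_0^{1/2}$. Otherwise we use $g\le2$. In both cases $g\le4C_*I_0^{1/2}$ in $G\cap B_{1/2}$. This is the desired inequality a.e.\ in $B_{1/2}$, and it holds everywhere by continuity.
\end{proof}

\section{Regularity at two-phase points\\ (Proof of Theorems \ref{thm:twophase} and \ref{thm:scalar})}\label{sec:twophase}

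In this section we use the tilt estimate twice. At unit scale it shows that the free boundaries are Lipschitz, and along blow-up sequences it shows that they are $C^1$. The second use relies on a Liouville theorem.

\begin{lem}\label{lem:liouville}
Let $v$ be a minimizer with $|\D v|\le2\partial_nv$. Then $\partial_nv>0$ in $\{v\ne0\}$. If $v$ is also a minimizing cone, then $\D v=|\D v|\,e$ in $\R^n$ for some unit vector $e$.
\end{lem}

\begin{proof}
In $\{v\ne0\}$ we have $\Delta\partial_nv=(p-1)|v|^{p-2}\partial_nv\le0$. If $\partial_nv$ vanished at a point of this set, it would vanish nearby, and so would $\D v$. This contradicts $\Delta v\ne0$.

Now let $v$ be a cone, and define $\nu$ and $g$ from $v$ and the direction $e_n$. Then $g\le1/2$, and $g$ is homogeneous of degree $0$. So the right-hand side of \eqref{eq:cacc2} vanishes for radial $\eta$. Hence $\nu$ equals a constant $e_D$ in each component $D$ of $\{v\ne0\}$.

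Euler's identity in $D$ reads $\ka v=|\D v|\ip{x,e_D}$. It shows that $\ip{x,e_D}\ne0$ and $\D v=\ka v\,e_D/\ip{x,e_D}$. So $v$ is a nonzero constant multiple of $|\ip{x,e_D}|^\ka$ in $D$. As $v=0$ on $\partial D$, the set $D$ is a half-space bounded by $e_D^\perp$. If there is a second component $D'$, it is the opposite half-space, and $e_{D'}=\pm e_D$. Both vectors have a positive last coordinate, so they are equal. Thus $\D v=|\D v|e_D$ a.e., and everywhere by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twophase}]
We proceed in three steps.

\medskip\noindent\emph{Step 1 (Lipschitz graphs).} By \eqref{eq:C1} and interpolation, $\D u-U'(x_n)e_n$ is uniformly small in $B_{7/8}$ when $\eps$ is small. Since $U'\ge0$, so is $|\D u|-\partial_nu$. We apply Theorem~\ref{thm:tilt} to $u_{x_0,1/8}$ for each $x_0\in B_{3/4}$. For a universal $\eps$, this gives
\begin{equation}\label{eq:mono}
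|\D u|\le2\partial_nu\quad\text{in }B_{3/4}\supset Q .
\end{equation}
Thus $u$ is nondecreasing in $Q$ along every vector $\tau$ with $|\tau-e_n|\le1/2$. We may also assume that $\pm u\ge U(1/4)/2$ where $\pm x_n\ge1/4$. It follows that $\{u>0\}$ and $\{u<0\}$ have the stated form, with Lipschitz functions $h^-\le h^+$ bounded by $1/4$. By Lemma~\ref{lem:liouville}, $\nu=\D u/|\D u|$ is defined in all of $Q\cap\{u\ne0\}$, and $\nu_n\ge1/2$ there.

\medskip\noindent\emph{Step 2 (Continuity of the normal).} We show that $\nu$ has a limit at every $x_0\in Q\cap\Gamma(u)$. This is clear if $\D u(x_0)\ne0$. Otherwise let $v$ be a blow-up at $x_0$, the limit of $u_j=u_{x_0,r_j}$. It inherits \eqref{eq:mono}, so $\D v=|\D v|e$ for some $e$, by Lemma~\ref{lem:liouville}. The functions $u_j$ are uniformly bounded in $B_2$ and converge in $C^1(\overline{B_1})$. By Theorem~\ref{thm:tilt},
$$
\sup_{B_{r_j/2}(x_0)\cap\{u\ne0\}}\frac12|\nu-e|^2\le C\big\||\D u_j|-\partial_eu_j\big\|_{L^2(B_1)}\to0 .
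$$
So $\nu(x)\to e$ as $x\to x_0$. Hence $\nu$ extends continuously to $Q\cap\overline{\{u\ne0\}}$.

\medskip\noindent\emph{Step 3 (Conclusion).} For small $t>0$, the set $Q\cap\{u=t\}$ is the graph of a smooth function $h_t$ on $B'_{1/2}$, with $\D h_t(x')=-(\nu'/\nu_n)(x',h_t(x'))$. As $t\to0$, $h_t$ decreases to $h^+$. By Step 2, $\D h_t$ converges pointwise and boundedly to the continuous function $-(\nu'/\nu_n)(x',h^+(x'))$. Therefore $h^+\in C^1(B'_{1/2})$. The same argument applies to $h^-$.

Finally, let $x_0$ be a point of either graph with $h^-(x_0')<h^+(x_0')$. Near $x_0$, $u$ vanishes on one side of a $C^1$ hypersurface. So $x_0\in\Gamma^0(u)$, and the blow-ups at $x_0$ vanish in a half-space. By Proposition~\ref{prop:half} and Lemma~\ref{lem:reg}, $x_0$ is regular. Hence $h^\pm$ are analytic in $\{h^-<h^+\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
Let $\Sigma$ be the set of points of $\Gamma(u)$ having no neighborhood in which each of $\Gamma^\pm(u)$ is either empty or a $C^1$ hypersurface. It is relatively closed, and $\Sigma\subset\Gamma^0(u)$ by the implicit function theorem.

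Let $x_0\in\Gamma^0(u)\setminus\cS_{n-3}$. Some blow-up at $x_0$ depends on only two variables. By Lemma~\ref{lem:basic}(3) and Proposition~\ref{prop:plane}, it belongs to $\Hf$ or equals $U(\ip{x,e})$ for some $e$. In the first case $x_0$ is regular, by Lemma~\ref{lem:reg}. In the second case Theorem~\ref{thm:twophase} applies, after a rotation, to some $u_{x_0,r}$. In both cases $x_0\notin\Sigma$. Thus $\Sigma\subset\cS_{n-3}$, and Lemma~\ref{lem:strata} gives $\dim\Sigma\le n-3$.
\end{proof}

\end{document}
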